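# Sequences of solutions to the Vafa-Witten equations whose curvatures diverge everywhere

Claude

*Autonomous unpublished manuscript*

ABSTRACT: Taubes's compactness theorem for the Vafa-Witten equations describes the limit of the renormalized self-dual 2-forms in a divergent sequence of solutions. It leaves open whether the connections converge away from the singular set. This paper shows that no a priori estimate, locally uniform in the metric, can make them converge. On a certain product of a surface and a torus, every SU(2) bundle carries a sequence of solutions whose curvatures have divergent $L^2$ norm on every open set, the metrics converging smoothly to a product Kähler metric. Every instanton number, however negative, occurs for metrics arbitrarily close to this one. The proof rests on a gluing theorem that produces solutions from nondegenerate $\mathbb Z/2$ harmonic self-dual 2-forms.

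## 1. Introduction

Fix a closed, connected, oriented Riemannian 4-manifold $X$ and a principal SO(3) bundle $P\to X$. Write $\mathfrak G$ for the adjoint bundle, and identify its fiber with $\mathbb R^3$ so that the bracket is the cross product. An oriented orthonormal coframe gives the frame $\omega_1=e^{23}+e^{14}$, $\omega_2=e^{31}+e^{24}$, $\omega_3=e^{12}+e^{34}$ of $\Lambda^+$. The Vafa-Witten equations [VW] for a connection $A$ and a section $a=\sum a_i\omega_i$ of $\Lambda^+\otimes\mathfrak G$ are

$$d_Aa=0,\qquad F_{23}+F_{14}=[a_2,a_3]\quad\text{and cyclically in }1,2,3. \tag{1.1}$$

Up to a constant rescaling of $a$, these are the equations of [T1]. The *instanton number* $k(P)=-\frac14p_1(P)$ is a positive multiple of $\int_X(|F_A^-|^2-|F_A^+|^2)$.

Mares [Ma] proved Uhlenbeck compactness for sequences along which the $L^2$ norm of $a$ is bounded. The remaining sequences are the subject of the following theorem, which is quoted here for context only.

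**Theorem 1.1** (Taubes [T1]): *Let $(A_n,a_n)$ solve (1.1) with $r_n=\|a_n\|_{L^2}\to\infty$. There are a closed set $Z$ of Hausdorff dimension at most 2, a real line bundle $\mathcal I\to X-Z$, a closed $\mathcal I$-valued self-dual form $\nu$, and isometric maps $\sigma_n:\mathcal I\to\mathfrak G$ such that a subsequence of $r_n^{-1}a_n-\nu\sigma_n$ tends to zero uniformly on compact subsets of $X-Z$.*

Remark 2 of [T1] points out that this theorem says nothing about convergence of the connections, unlike its analogs in [T2] and [T3]. The curvature component along $\sigma_n$ is not controlled. It enters the instanton number with a positive sign, but so does a contribution of unknown sign from the neighborhood of $Z$. This raises two related questions. Is there an a priori bound for the curvature away from $Z$? Is there a Bogomolov inequality, that is, an a priori lower bound for the instanton number of a solution?

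The answer to both is no. Let $N$ be an even positive integer and $T=\mathbb C/\mathbb Z^2$. The permutations $j\mapsto j+1$ and $j\mapsto-j$ of $\mathbb Z/(N+1)$ define a cover $\Sigma\to T$ of degree $N+1$ with a single ramification point $o$. The pull-back $\varpi$ of the standard holomorphic 1-form equals $z^Ndz$ in a coordinate centered at $o$. Give $\Sigma$ a conformal metric equal to $|dz|^2$ near $o$. Let $g$ be the product metric on $\Sigma\times T$, let $w$ be the coordinate on the second factor, and put

$$\nu_0=\mathrm{Re}(\varpi\wedge dw),\qquad f_0=\mathrm{Re}(\varpi\wedge d\bar w),\qquad Z_0=\{o\}\times T .$$

Both forms are closed and vanish exactly on $Z_0$. The first is self-dual and the second is anti-self-dual.

**Theorem 1.2**: *Suppose that $N$ is sufficiently large, and let $P\to\Sigma\times T$ be any SO(3) bundle with $w_2(P)=0$. There are metrics $g_n$ that converge to $g$ in $C^\infty$, and smooth solutions $(A_n,a_n)$ of (1.1) on $P$ for $g_n$, such that*

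$$\int_U|F_{A_n}|^2\to\infty\quad\text{for every non-empty open set }U .$$

*More precisely, there are numbers $r_n\to\infty$ and unit sections $\sigma_n$ of $\mathfrak G$ over $X_n=\{\mathrm{dist}(\cdot,Z_0)\ge1/n\}$ with*

$$\int_{X_n}\big(|F_{A_n}-4\pi n f_0\sigma_n|^2+|r_n^{-1}a_n-\nu_0\sigma_n|^2\big)\to0 .$$

Thus the renormalized 2-forms have a limit of the simplest kind, while no subsequence of the connections is bounded in $L^2_1$ on any open set, in any gauge.

**Theorem 1.3**: *For the same $N$, each $C^\infty$ neighborhood of $g$ contains, for each integer $k$, a metric for which (1.1) has a solution with instanton number $k$.*

REMARK 1: The metric in Theorem 1.2 varies with $n$. The convergence can be made as fast as desired, so the $g_n$ can be taken to lie on a smooth path that ends at $g$. The theorems therefore exclude all estimates whose constants are locally uniform in the metric. It is not proved here that a single metric carries such a sequence, and nothing is claimed about generic metrics.

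REMARK 2: The main tool, Theorem 4.1, holds on any closed oriented 4-manifold. It is a converse to Theorem 1.1 for nondegenerate limits, up to an arbitrarily small change of metric.

REMARK 3: Tanaka [Ta] studied divergent sequences under the assumption that the curvature does not concentrate, and Chen [Ch] studied them on Kähler manifolds. Taubes [T4] constructed divergent sequences on products of a torus and a surface for the equations with a non-zero mass term. That term feeds $a$ linearly into the curvature, and it is absent from (1.1).

### a) Outline of the proof

The solutions are glued from abelian data that are branched along a smooth surface. Such a surface contributes $-e/16$ to the instanton number, where $e$ is its normal Euler number. A non-orientable surface can have $e>0$ even when it lies in a ball.

Section 2 collects the linear theory of branched harmonic forms. Section 3 constructs, for the Euclidean metric, a harmonic self-dual form of polynomial growth that is branched along a compact surface with $e=16$. Sections 4–6 prove the gluing theorem.

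Section 7 perturbs $\nu_0$ slightly to create any number $M$ of isolated zeros of high order, and inserts a tiny copy of the Euclidean model at each. This lowers the instanton number by $M$ at the cost of an arbitrarily small change of metric. The deficit is made up by a large multiple of $f_0$.

Several ideas are borrowed. The Nash-Moser argument in Section 3 follows Donaldson's treatment of multivalued harmonic functions [Do]; see also [HPW]. Euclidean models are inserted into $\mathbb Z/2$ harmonic 1-forms in [Ya], [CHY] and [CHS]. The last two papers absorb the error into the metric, an idea that goes back to Calabi. Desingularization by the fiducial solution of Hitchin's equations is due to Mazzeo, Swoboda, Weiss and Witt [MSWW]; higher dimensional constructions of this kind are in [Pa] and [T4]. The analysis along circles of zeros is Witten's localization [Wi].

### b) Conventions

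The symbol $\|\cdot\|$ denotes the $L^2$ norm and $\|\cdot\|_4$ the $L^4$ norm. The notation $x\lesssim y$ means $x\le c_0y$ with $c_0$ independent of the large or small parameter under discussion. The function $\chi$ is smooth, equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. The ball of radius $R$ in $\mathbb R^4$ is $\mathbb B_R$. Unique continuation [Ar] is used freely for closed self-dual and anti-self-dual forms.

### c) Adjusting the metric

A metric is determined by its volume form and by $\Lambda^+$, and $\Lambda^+$ can be any 3-plane bundle on which the wedge product is positive. All changes of metric in Sections 4–7 preserve the volume form.

Suppose that $\nu$ is self-dual and nowhere zero on a compact set, and that $\nu'$ is close to $\nu$. The span of $\nu'$ and $\nu^\perp\subset\Lambda^+$ defines a nearby metric for which $\nu'$ is self-dual. The metric does not change where $\nu'$ was already self-dual.

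**Lemma 1.4**: *Let $\mathcal S$ be a compact connected domain on which a self-dual form $\nu$ and an anti-self-dual form $f$ are nowhere zero. Let $\nu',f'$ be closed forms, $C^\infty$ close to $\nu,f$, which are respectively self-dual and anti-self-dual on a fixed collar of $\partial\mathcal S$. Assume that $\int_{\mathcal S}\nu'\wedge f'=0$. Then $\nu'$ is self-dual and $f'-db$ is anti-self-dual for a small change of metric and a small 1-form $b$, both supported in the interior of $\mathcal S$.*

*Proof*: Write $\nu'\wedge f'=d\gamma$ with $\gamma$ small and compactly supported. Since $\nu'$ is nondegenerate, $\gamma=b\wedge\nu'$ for a unique $b$. Then $f''=f'-db$ obeys $\nu'\wedge f''=0$. Project $\nu^\perp\subset\Lambda^+$ along $f''$ to the wedge annihilator of $f''$, and let the image and $\nu'$ span the new $\Lambda^+$. ∎

## 2. Harmonic forms branched along a surface

Here $Z\subset X$ is a non-empty closed embedded surface, possibly disconnected or non-orientable, and $t$ is the distance to $Z$. The flat Euclidean line bundle $\mathcal I\to X-Z$ has holonomy $-1$ on each meridian. Forms take values in $\mathcal I$.

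### a) The $L^2$ theory

These forms are the anti-invariant forms on the branched double cover. If $te^{i\theta/2}$ is used as a normal coordinate there, then the pulled back metric is uniformly equivalent to a smooth one. A logarithmic cut-off shows that an $L^2$ form which is closed off $Z$ is closed on the whole cover. Hodge theory therefore splits the closed $L^2$ 2-forms as

$$\mathcal E\oplus\mathcal H^+\oplus\mathcal H^- .$$

The closed subspace $\mathcal E$ consists of derivatives of $L^2$ 1-forms. The spaces $\mathcal H^\pm$ of closed self-dual and anti-self-dual forms are finite dimensional.

An element $e\in\mathcal E$ has zero wedge pairing with every closed $L^2$ form, so $\|e^+\|=\|e^-\|$. It follows that $e\mapsto e^\pm$ maps $\mathcal E$ isomorphically onto the orthogonal complement of $\mathcal H^\pm$. In particular, for each anti-self-dual $\eta\in L^2$ there is a unique $S\eta\in\mathcal E\oplus\mathcal H^-$ with $(S\eta)^-=\eta$, and $\|S\eta\|\le\sqrt2\|\eta\|$.

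A punctured tube around $Z$ has no cohomology with coefficients in $\mathcal I$, because a meridian has none.

### b) Behavior near $Z$

Let $\mathcal A^\gamma$ consist of the sections $u$ such that $t^{-\gamma}\nabla_{V_1}\cdots\nabla_{V_l}u$ is bounded whenever $V_1,\dots,V_l$ are smooth vector fields tangent to $Z$. Using at most $l$ fields from a finite generating set defines its $l$'th norm.

Choose a local oriented coframe along $Z$ with $e^1,e^2$ normal, and extend it by parallel transport along normal geodesics. Let $z=te^{i\theta}$ be the corresponding normal coordinate, and let $\Omega=(e^1+ie^2)\wedge(e^3+ie^4)$. A self-dual form can be written as $\mathrm{Re}(\varphi\Omega)+u_3\omega_3$. Expressions such as $\mathrm{Re}(Bz^{1/2}\Omega)$ are understood invariantly, so that $B$ is a section of a 2-plane bundle over $Z$.

If $\gamma\notin\mathbb Z+\frac12$, then $\partial_{\bar z}$ on a tube has a right inverse $T_\gamma:\mathcal A^{\gamma-1}\to\mathcal A^\gamma$ that loses a fixed number of derivatives. Indeed, on the mode $e^{ij\theta}$, with $j\in\mathbb Z+\frac12$, one must invert $\partial_t-j/t$. Integrate from $t=0$ if $j<\gamma$, and from the boundary of the tube if $j>\gamma$.

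Section 3 uses a family of metrics $g_\xi$, with $\xi$ a section of a bundle over $Z$. These metrics share the same normal coordinates $z$, and their coefficients are smooth functions of position and of the 2-jet of $\xi$. Write $|\cdot|_l$ for the $C^l$ norm on $Z$. Call a family of linear maps *tame* if there is an $m$ such that, when $|\xi|_m$ is small, the $l$'th norm of the image of $\kappa$ is at most

$$C_l(\|\kappa\|_{l+m}+|\xi|_{l+m}\|\kappa\|_m),$$

and if its first two $\xi$-derivatives are bounded with a finite loss of derivatives. Compositions of tame families are tame.

**Lemma 2.1**: *Let $\kappa\in\mathcal A^0$ be a 2-form, and let $u$ be a closed $L^2$ form with $u-\kappa$ self-dual.*

- *There is a smooth $c$ with $u=\mathrm{Re}(cz^{-1/2}\Omega)$ modulo $\mathcal A^0$.*
- *If $\kappa\in\mathcal A^1$ and $c=0$, then there is a smooth $B$ with $u=\mathrm{Re}(Bz^{1/2}\Omega)$ modulo $\mathcal A^1$.*
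- *If $\kappa=0$ near $Z$, then $u_3\in\mathcal A^{1/2}$, and the two remainders lie in $\mathcal A^\gamma$ for all $\gamma<\frac12$ and all $\gamma<\frac32$ respectively.*
- *For the metrics $g_\xi$, take $u$ in the fixed space $\mathcal E\oplus\mathcal H^-$ defined by $g_0$. Then $\kappa$ determines $u$, and $c$, $B$ and the remainders are given by tame families.*

*Proof*: Let $\pi$ be the anti-self-dual projection, so that $\pi(u-\kappa)=0$. If $V$ is tangent to $Z$, then

$$\pi\mathcal L_Vu=\pi\mathcal L_V\kappa-(\mathcal L_V\pi)(u-\kappa).$$

The difference quotients of $u$ along the flow of $V$ lie in $\mathcal E$, where $\|e\|=\sqrt2\|\pi e\|$. Hence $\mathcal L_Vu\in\mathcal E$, with its norm bounded by the right hand side. Iteration puts all such derivatives in $L^2$. The Sobolev inequality in the variable $\log t$ then gives $u\in\mathcal A^{-1}$.

Write $u-\kappa=\mathrm{Re}(\varphi\Omega)+u_3\omega_3$. The equation $d(u-\kappa)=-d\kappa$ expresses $\partial_{\bar z}\varphi$ and $\partial_zu_3$ in terms of $d\kappa$, of $u-\kappa$, and of derivatives of $u-\kappa$ along fields tangent to $Z$. Suppose that these lie in $\mathcal A^{\gamma-1}$. Then $u_3\in\mathcal A^\gamma$, because $\partial_\theta$ is invertible. If $\gamma\notin\mathbb Z+\frac12$, then $\varphi-T_\gamma\partial_{\bar z}\varphi$ is a series in the powers $z^j$, $j\in\mathbb Z+\frac12$.

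The case $\gamma=0$ gives the first bullet and $\gamma=1$ gives the second. One more application gives the third.

For the last bullet, $\pi$ remains an isomorphism on $\mathcal E\oplus\mathcal H^-$ under $C^0$ small changes of metric. The Leibniz rule and interpolation make the iterated $L^2$ estimates tame. Moreover, $u$ is obtained by inverting an operator between the corresponding Sobolev spaces that depends smoothly on the metric, and this bounds the $\xi$-derivatives. The subsequent steps use only the fixed operators $T_\gamma$, Laurent coefficients, and differential operators whose coefficients are smooth in a finite jet of $\xi$. ∎

A closed self-dual $L^2$ form is called *nondegenerate* if $c=0$ and $B$ is nowhere zero.

**Lemma 2.2**: *Given $c$, there is a form $\mathsf U\in\mathcal E$, supported near $Z$ and depending linearly and tamely on $c$, with $\mathsf U=\mathrm{Re}(cz^{-1/2}\Omega)$ modulo $\mathcal A^0$ and $\mathsf U^-\in\mathcal A^1$. Given $B$, there is a form $\mathsf U\in\mathcal E$, supported near $Z$, with $\mathsf U=\mathrm{Re}(Bz^{1/2}\Omega)$ modulo $\mathcal A^1$ and with $\mathsf U^-$ vanishing to infinite order on $Z$.*

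*Proof*: Work locally, applying a partition of unity to the data and a radial cut-off to the primitives. Put $\vartheta=e^3+ie^4$. Start with $d\,\mathrm{Re}(2cz^{1/2}\vartheta)$ or $d\,\mathrm{Re}(\frac23Bz^{3/2}\vartheta)$. The anti-self-dual part lies in $\mathcal A^0$ or $\mathcal A^1$ respectively.

If $\beta,\beta'\in\mathcal A^{j+1}$, then modulo $\mathcal A^{j+1}$ the anti-self-dual components of $d\,\mathrm{Re}(\beta\vartheta+\beta'dz)$ are non-zero multiples of $\partial_{\bar z}\beta$ and $\mathrm{Im}\,\partial_{\bar z}\beta'$. So $T_{j+1}$ supplies an exact correction in $\mathcal A^j$ that improves an error in $\mathcal A^j$ to one in $\mathcal A^{j+1}$. Apply this once in the first case. In the second, iterate and sum the primitives asymptotically. ∎

### c) Approximation

**Lemma 2.3**: *Let $C\subset X$ be compact with $X-(C\cup Z)$ connected, and let $U$ be a ball in this complement. Let $u$ be a closed $L^2$ form that is self-dual on $C$. Then $u|_C$ is an $L^2(C)$ limit of closed $L^2$ forms whose anti-self-dual parts are smooth and supported in $U$.*

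*Proof*: Let $\beta$ be self-dual, supported in $C$, and orthogonal to all the approximating forms. These include $\mathcal H^+$, so $\beta=e^+$ with $e\in\mathcal E$. Every closed $u'$ obeys $\langle u',\beta\rangle=\langle u'^-,e^-\rangle$. Taking $u'=S\eta$ with $\eta$ supported in $U$ shows that $e=0$ on $U$. Since $e$ is closed and anti-self-dual off $C$, it vanishes off $C$. Taking $u'=u$ now gives $\langle u,\beta\rangle=0$. ∎

## 3. A Euclidean model with instanton number $-1$

### a) The surface

Let $\mathcal O$ be the orientation bundle of $Z$. A *flat model along $Z$* is a flat SO(3) connection $A^\flat$ on a punctured tube, together with a parallel splitting

$$\mathfrak G=\mathcal I\oplus(\mathcal I\otimes\mathcal O)\oplus\mathcal O .$$

Let $\sigma$ and $\mathbf n$ denote the inclusions of the first and last summands. Extend $\mathfrak G$ across $Z$ by declaring smooth the frame obtained from $(\sigma,[\mathbf n,\sigma],\mathbf n)$ by rotating through $\theta/2$ about $\mathbf n$.

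From now on $d\theta$ denotes the connection form of the normal circle bundle. The product $d\theta\,\mathbf n$ is globally defined. For small $\delta$, the connection $A^\flat-\frac12\chi(t/\delta)\,d\theta\,\mathbf n$ is smooth across $Z$. Its curvature is $\pi\mathbf n$ times a Thom form of the normal bundle. So the tube contributes $e(Z)/4$ to $p_1$, where $e(Z)$ is the normal Euler number.

**Proposition 3.1**: *There are a surface $Z\subset S^4$ and a flat SO(3) connection $A^\flat$ on $S^4-Z$, with a parallel line subbundle $\mathcal I$, such that:*

- *$A^\flat$ is a flat model along $Z$, and $e(Z)=16$.*
- *There is a nowhere zero coefficient $B$.*
- *$H^1(S^4-Z;\mathcal I)=0$.*

*Proof*: Choose a real polynomial $p$ of bidegree $(4,4)$ on $\mathbb{CP}^1\times\mathbb{CP}^1$ that is positive on the real points and has a smooth zero locus. This curve has genus 9 and square 32. The double cover $y^2=p$ is a K3 surface.

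The covering involution $\iota$ and complex conjugation $\mathfrak c$ generate an action of $(\mathbb Z/2)^2$. The fixed set of $\mathfrak c$ consists of the two tori $y=\pm\sqrt p$, that of $\iota$ is the curve, and $\iota\mathfrak c$ acts freely. The quotient is that of $S^2\times S^2$ by a product of reflections. This is the double of $D^2\times D^2$, hence $S^4$. Give it the induced orientation.

The branch locus is a disjoint union $Z_1\cup Z_2$. Here $Z_1$ is a torus with $e=0$. The surface $Z_2$ is the quotient of the curve by conjugation, so it has Euler characteristic $-8$ and $e=16$.

The three non-trivial characters of $(\mathbb Z/2)^2$ define $A^\flat$. Let $\mathcal I$ be the summand on which $\iota\mathfrak c$ acts trivially. The summand on which $\mathfrak c$ acts trivially extends over $Z_1$, and it is trivial there because $Z_1$ is covered by two tori. The summand on which $\iota$ acts trivially extends over $Z_2$, and it is $\mathcal O$ there because conjugation reverses the orientation of the curve. Thus $A^\flat$ is a flat model.

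Now take the connected sum, at points of $Z_2$, with eight unknotted tori in $S^4$. The flat model extends and $e$ does not change. The Euler characteristic of $Z_2$ becomes $-24$.

The square of $Bz^{1/2}\Omega$ transforms as $z\,dz^2dw^2$, with $w$ a conformal coordinate on $Z$. So twice the twisted Euler number of the bundle of coefficients $B$ is $-3e-2\chi(Z_i)$, where $\chi(Z_i)$ is the Euler characteristic. This is zero on both components, which gives the second bullet.

The double cover defined by $\mathcal I$ is the connected sum of the Enriques surface $K3/\iota\mathfrak c$ with eight copies of $S^2\times S^2$. It has $b_1=0$, which gives the third bullet. ∎

### b) The harmonic forms

Use stereographic projection to place this $Z$ in $\mathbb B_1$, and trivialize the flat bundle outside $\mathbb B_1$. Section 2 applies with a conformal metric on $S^4$ that is Euclidean on $\mathbb B_4$.

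Let $Q$ be an ordinary closed self-dual form on $\mathbb B_3$. A branched closed self-dual $L^2$ form $u$ on $\mathbb B_3$ is said to be *driven by $Q$* if $u-Q$ extends to a closed self-dual $L^2$ form on $\mathbb R^4-\overline{\mathbb B}_1$. This extension is the *tail*. The same terms apply to anti-self-dual forms.

**Proposition 3.2**: *There are a closed self-dual polynomial form $Q_*$, an integer $K$ and a number $\epsilon_0>0$ with the following property. Let $Q$ and $Q'$ be closed forms on $\mathbb B_3$, respectively self-dual and anti-self-dual, with $|Q-Q_*|\le\epsilon_0$ and $|Q'|\le1$. Then, after a small isotopy of $Z$, there exist:*

- *a nondegenerate form $\nu$ driven by $Q$;*
- *an anti-self-dual form $f=db$, with $b\in L^2$, driven by $Q'+Q''$, where $Q''$ is a closed anti-self-dual polynomial form of degree less than $K$.*

*The coefficients of $Q''$ and the $L^2$ norms of the tails are bounded independently of $Q$ and $Q'$.*

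*Proof*: There are five parts.

*Part 1*: Let $\mathsf U_0$ be given by Lemma 2.2 for a nowhere zero $B_0$. For small $\delta$, call a smooth anti-self-dual form $\eta$ *admissible* if it vanishes where $t\le\delta/2$ and differs from $\mathsf U_0^-$ by at most $\delta^3$ in $C^{l_0}$. The integer $l_0$ is specified in Part 3. The form $\eta_\delta=(1-\chi(t/\delta))\mathsf U_0^-$ is within $\delta^4$ of $\mathsf U_0^-$ when $\delta$ is small.

For a small normal field $\xi$, let $Z_\xi$ be its graph. Choose a diffeomorphism $\psi_\xi$, supported in a fixed tube and depending smoothly on the 1-jet of $\xi$, that takes small normal discs of $Z$ isometrically to those of $Z_\xi$. Let $g_\xi$ be the pulled back metric.

If $|\xi|_0<\delta/4$, then $\kappa=\psi_\xi^*\eta$ is smooth and vanishes near $Z$. By Taylor's theorem, its $\mathcal A^1$ norms and those of its $\xi$-derivatives are bounded by ordinary $C^l$ norms, uniformly in $\delta$. Let $u$ be the corresponding solution from Lemma 2.1, and write its coefficient as $c(\xi)=\mathcal C_\xi\kappa$.

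Parts 2 and 3 show that, for small $\delta$ and any admissible $\eta$, there is a smooth $\xi$ with $c(\xi)=0$ and with $B$ nowhere zero.

*Part 2*: Let $\mathsf U$ be given by Lemma 2.2 for $c(\xi)$. Put $\kappa_c=\mathsf U^-$, $\hat u=u-\mathsf U$ and $\hat\kappa=\kappa-\kappa_c$. The second bullet of Lemma 2.1 applies to $\hat u$ and defines $B(\xi)$.

Let a dot denote the derivative in a direction $\zeta$, and let $V=(\psi_\xi^{-1})_*\dot\psi_\xi$. Then $\dot\pi=\mathcal L_V\pi$ and $\dot\kappa=\mathcal L_V\kappa$. Differentiate the equation $\pi(\hat u-\hat\kappa)=0$ with $\hat\kappa$ held fixed, and subtract the result of applying $\mathcal L_V$ to it. This gives

$$\pi(\dot{\hat u}-\mathcal L_V\hat u+\mathcal L_V\hat\kappa)=0 .$$

The form $\mathcal L_V\hat u=d\iota_V\hat u$ lies in $\mathcal E$, and its $z^{-1/2}$ coefficient is $\frac12B\,dz(V)$. Therefore $\dot{\mathcal C}\hat\kappa=\frac12B\,dz(V)-\mathcal C\mathcal L_V\hat\kappa$, and so

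$$\dot c=\tfrac12B\,dz(V)+\dot{\mathcal C}\kappa_c+\mathcal C\mathcal L_V\kappa_c .$$

The first term is $\mathsf M_\xi\zeta$ for a bundle map $\mathsf M_\xi$ that is invertible where $B\ne0$. The other two are bilinear in $c$ and $\zeta$. Tameness and Taylor's theorem now give, for some $m\ge2$,

$$\begin{aligned}&|c(\xi)|_l+|B(\xi)|_l\le C_l(1+|\xi|_{l+m}),\\ &|c(0)|_0\lesssim\delta^3,\qquad |B(\xi)-B_0|_0\lesssim\delta^3+|\xi|_m,\\ &|c(\xi+\zeta)-c(\xi)-\mathsf M_\xi\zeta|_0\lesssim(|\zeta|_m+|c(\xi)|_m)\,|\zeta|_m .\end{aligned}\tag{3.1}$$

*Part 3*: Choose $l_0$ so that the constants in (3.1) for $l\le21m$ are independent of $\delta$ and $\eta$. Put $e_0=\delta^2$, $e_{j+1}=e_j^{3/2}$ and $\Lambda_j=e_j^{-1/(10m)}$. Starting from $\xi_0=0$, set

$$\xi_{j+1}=\xi_j-J_jq_j,\qquad q_j=\mathsf M_{\xi_j}^{-1}c(\xi_j),$$

where $J_j$ is a standard smoothing operator at frequency $\Lambda_j$. The claim is that $|c(\xi_j)|_0\le e_j$ for all $j$. Assume this through step $j$.

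The increments have $C^m$ norm $\lesssim e_i^{0.9}$. Their sum is $\lesssim\delta^{1.8}$, so (3.1) continues to apply. Its first line gives

$$1+|\xi_{i+1}|_{l+m}\le C_le_i^{-0.1}(1+|\xi_i|_{l+m}).$$

Since $\prod_{i<j}e_i\ge e_j^2$, this implies that $|c(\xi_j)|_l+|q_j|_l\le C_l'e_j^{-0.3}$.

Take $l=21m$. Interpolation gives $|c(\xi_j)|_m\lesssim e_j^{0.9}$, and the smoothing error is $|(1-J_j)q_j|_0\lesssim e_j^{2.1-0.3}$. The last line of (3.1) then gives $|c(\xi_{j+1})|_0\lesssim e_j^{1.8}$. This closes the induction when $\delta$ is small.

Interpolation also gives $|q_j|_l\le C_l''e_j^{0.35}$ for every $l$. Thus $\xi_j$ converges in $C^\infty$ to the required $\xi$, and $|\xi|_m\lesssim\delta^{1.8}$.

*Part 4*: Fix a small $\delta$ and a ball $U$ outside $\mathbb B_4$. The form $S\eta_\delta$ is self-dual on $C=\{t\le\delta\}$. Lemma 2.3 gives a closed form $u'$, as near to $S\eta_\delta$ on $C$ as desired, with $u'^-$ supported in $U$. Let $Q_0$ be the ordinary closed form on $S^4$ with the same anti-self-dual part. Then $u'$ is driven by $Q_0$. Let $Q_*$ be a Taylor polynomial of $Q_0$ that approximates it closely on $\mathbb B_3$.

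Given $Q$ near $Q_*$, write $Q-Q_0=d\alpha$ with $\alpha$ small. Put $\chi_1=1-\chi(|x|)$. The form

$$u''=u'+d(\chi_1\alpha)-S\big((d(\chi_1\alpha))^-\big)$$

is self-dual on $\mathbb B_3$, is driven by $Q$, and is still near $S\eta_\delta$ on $C$.

The difference $u''-S\eta_\delta$ is harmonic on the punctured tube. So it has a primitive that is small in $C^{l_0+1}$ where $0.6\delta\le t\le0.9\delta$. Cutting off this primitive yields a closed form $v$ that vanishes for $t\le0.6\delta$ and equals the difference for $t\ge0.9\delta$.

If the approximations are close enough and $\epsilon_0$ is small, then $\eta=-v^-$ is within $\delta^4$ of $\eta_\delta$ and so is admissible. With $\xi$ and $u$ from Part 3, the form $\nu=(\psi_\xi)_*u+v$ is self-dual, nondegenerate along $Z_\xi$, and driven by $Q$.

*Part 5*: Write $Q'=d\alpha$, and let $\mathfrak o(Q')$ be the projection of $(d(\chi_1\alpha))^+$ to $\mathcal H^+$. If this projection is zero, then subtracting an element of $\mathcal E$ from $d(\chi_1\alpha)$ gives an exact anti-self-dual form driven by $Q'$. It is therefore enough to show that $\mathfrak o$ maps the polynomial forms onto $\mathcal H^+$.

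Suppose that $h\in\mathcal H^+$ is orthogonal to their image. By Taylor approximation, it is orthogonal to $\mathfrak o(Q')$ for every closed anti-self-dual $Q'$ on $\mathbb B_4$. Given a self-dual $\beta$ supported in $U$, take an ordinary 1-form $\alpha$ on $S^4$ with $(d\alpha)^+=\beta$. Then

$$0=\int h\wedge d(\chi_1\alpha)=\langle h,\beta\rangle .$$

So $h$ vanishes on $U$, and hence everywhere.

Thus polynomials of degree less than some $K$ suffice for $Z$. The space $\mathcal H^+$ depends continuously on the metric in the $C^0$ topology. If $\delta$ was chosen small enough, the same $K$ serves for every $Z_\xi$, with uniform bounds. ∎

## 4. Limiting configurations

Return to a general $X$. A *limiting configuration* consists of a metric $g$, a pair $(Z,\mathcal I)$ as in Section 2, and the following data:

- A nondegenerate closed self-dual form $\nu$.
- An SO(3) connection $A$ over $X-Z$ with a parallel isometric map $\sigma:\mathcal I\to\mathfrak G$. Its curvature is $f\sigma$, with $f$ anti-self-dual and in $L^2$. Near $Z$ it equals $A^\flat+b\sigma$, with $A^\flat$ a flat model.

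Lemma 2.1, with the orientation reversed, shows that $f\in\mathcal A^{-1/2}$ and that the restriction of $f$ to the level sets of $t$ tends to zero with $t$. Radial integration therefore gives a primitive in $\mathcal A^{1/2}$. After a gauge transformation, assume that $b\in\mathcal A^{1/2}$.

Let $\Gamma$ be the zero set of $\nu$ in $X-Z$. It is compact.

**Theorem 4.1**: *Suppose that a limiting configuration has the following two properties.*

- *Every class in $H^1(X-Z;\mathcal I)$ vanishes on a neighborhood of $\Gamma$.*
- *There is a closed form $\tau$ with compact support in $X-Z-\Gamma$ and $\int\tau\wedge f\ne0$.*

*Fix a $C^\infty$ neighborhood of $g$, a compact set $C\subset X-Z-\Gamma$ and $\delta>0$. For each sufficiently large $r$, some metric in the neighborhood has a smooth solution $(A',a')$ of (1.1) on the extension of $\mathfrak G$ over $Z$ with*

$$\int_C\big(|F_{A'}-f\sigma|^2+|r^{-1}a'-\nu\sigma|^2\big)<\delta .$$

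This theorem is proved in Section 6. Its hypotheses are assumed until then.

### a) A family of metrics

**Lemma 4.2**: *There is a smooth family $(g_y,\nu_y)$, for $y$ near 0 in $\mathbb R^{\dim\mathcal H^+}$, with $\nu_y$ closed and self-dual for $g_y$. It equals $(g,\nu)$ at $y=0$, and near $Z\cup\Gamma$ for all $y$. The derivatives $\varsigma_j$ at $y=0$ of the $g_y$-self-dual part of $f$ project to a basis of $\mathcal H^+$.*

*Proof*: Let $\varsigma$ be a self-dual form that is pointwise orthogonal to $\nu$ and is compactly supported where $\nu$ and $f$ are non-zero. Replace $\Lambda^+$ by the graph of $\omega\mapsto-y\langle\varsigma,\omega\rangle f/|f|^2$. This keeps $\nu$ self-dual, and the derivative of $f^+$ is $\varsigma$.

An element of $\mathcal H^+$ orthogonal to all such $\varsigma$ is a function times $\nu$ on some ball. The function is constant because both forms are closed. By unique continuation the element is a multiple of $\nu$.

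That last direction is supplied by $\nu_y=\nu+y\tau$, with the metric from Section 1c. Indeed, $\int\nu_y\wedge f=y\int\tau\wedge f$. ∎

The class of $f$ has an anti-self-dual representative for a nearby metric exactly when it is orthogonal to that metric's $\mathcal H^+$. Lemma 4.2 says that the $y$-derivative of this obstruction is invertible.

The implicit function theorem then has the following consequence. Any small deformation of the pair $(g,\nu)$, supported away from $Z$, can be corrected by a small $y$ so that $f+d\beta$ is anti-self-dual for a small $d\beta\in\mathcal E$. With the connection $A+\beta\sigma$, the result is again a limiting configuration.

### b) The other zeros of $\nu$

**Lemma 4.3**: *An arbitrarily small deformation of the limiting configuration makes $\nu$ vanish transversally on $\Gamma$. Then $\Gamma$ is a union of circles on which $\mathcal I$ is trivial. Further arbitrarily small deformations, which fix $(g,\nu)$ near $\Gamma$, change the holonomy of $A$ around any given circle.*

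*Proof*: Local closed self-dual forms span $\Lambda^+$ at each point. (This is standard, and in Section 7 the metric is flat near $\Gamma$.) Apply Lemma 2.3 with $C$ a small ball about a point of $\Gamma$ and with $U$ disjoint from $\Gamma$. By compactness, finitely many closed forms are self-dual near $\Gamma$ and span $\Lambda^+\otimes\mathcal I$ there. They are exact near $Z$, so they can be cut off there.

Add a small generic combination of them to $\nu$. Sard's theorem gives transversality. Adjust the metric by Section 1c and then by Lemma 4.2. The derivative of $\nu$ identifies the orientable normal bundle of a circle with $\Lambda^+\otimes\mathcal I$, so $\mathcal I$ is trivial on the circle.

Near a given circle, let $\alpha$ be a closed 1-form with period 1, and write $\alpha\wedge\nu=d\gamma$. Let $\chi'$ be a cut-off function equal to 1 near the circle, and define $\beta$ by $\beta\wedge\nu=d(\chi'\gamma)$. Then $\beta=\alpha$ near the circle, and $(d\beta)^+$ is pointwise orthogonal to $\nu$ and $L^2$-orthogonal to $\mathcal H^+$.

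The zero set of $f$ has measure zero. So $(d\beta)^+$ can be approximated in $L^2$ by a form $\varsigma$ of the kind used in Lemma 4.2. Deform the metric using $\varsigma$, and correct by $y$. The velocity of $y$ is as small as the approximation error, so the velocity of $f$ is $L^2$ close to $-d\beta$.

By the first hypothesis of Theorem 4.1, the period of a primitive around the circle is well defined. By elliptic estimates it is $L^2$-continuous on the elements of $\mathcal E$ that are anti-self-dual near $\Gamma$. The velocity of the holonomy angle is therefore close to $-1$. ∎

Assume from now on that $\Gamma$ is transversal. Proposition 5.3 singles out at most one *resonant* holonomy for each circle, determined by $(g,\nu)$ near that circle. By Lemma 4.3, assume that these values are avoided.

Fix a space $\mathfrak h$ of closed 1-forms that vanish near $Z\cup\Gamma$ and that maps isomorphically to $H^1(X-Z;\mathcal I)$. The estimates that follow hold uniformly when $A$ is replaced by $A+\alpha\sigma$ with $\alpha$ in a bounded subset of $\mathfrak h$. The tubes around $Z$ and $\Gamma$ are taken thin enough to miss the supports of $\mathfrak h$ and of the deformation in Lemma 4.2.

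## 5. The approximate solution and its linearization

Fix $\varepsilon=\frac1{100}$. For large $r$, put $\rho=r^{-2/3}$ and $\varrho=(\rho^2+t^2)^{1/2}$. Away from $Z$, the parts of a section along and orthogonal to $\sigma$ are denoted by $u_\parallel$ and $u_\perp$.

### a) The linearized operator

Equations (1.1) describe the critical points of

$$W(A,a)=\int_X\Big(\sum_i\langle a_i,F_i\rangle-\langle a_1,[a_2,a_3]\rangle\Big),\qquad F_1=F_{23}+F_{14},\ \text{etc.}$$

Regard $\omega_1,\omega_2,\omega_3$ as three more orthonormal covectors $e^5,e^6,e^7$. Let $\nabla_1,\dots,\nabla_4$ be the covariant derivatives, put $\nabla_{4+i}=[a_i,\cdot\,]$, and write $D=(\nabla_1,\dots,\nabla_7)$.

The form $\phi=\sum e^{4+i}\wedge\omega_i-e^{567}$ is the standard $G_2$ 3-form, and $W$ is a reduction of the associated Chern-Simons functional (see [DS]). Let $E$ be the gradient of $W$ at $(A,a)$. For a section $v$ of $(\Lambda^1\oplus\Lambda^+)\otimes\mathfrak G$, the gradient at $(A,a)+v$ is $E+Hv+\mathcal Q(v)$, where

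$$(Hv)_i=\sum\phi_{ijk}\nabla_jv_k,\qquad \mathcal Q(v)_i=\tfrac12\sum\phi_{ijk}[v_j,v_k].$$

On pairs $u=(\xi,v)$, with $\xi$ now a section of $\mathfrak G$, define

$$Lu=(D^*v,\ D\xi+Hv)=\sum_{i=1}^7\gamma_i\nabla_iu .$$

The $\gamma_i$ are octonion multiplications, so they are anticommuting orthogonal complex structures. The operator $L$ is self-adjoint. The difference $L^2-D^*D$ is a sum of Riemann curvature terms and brackets with $F_A$, $\nabla_Aa$ and $[a_i,a_j]$. Gauge invariance gives $HD\xi=[E,\xi]$.

### b) The fiducial solution

There is a radial function $h$ on $\mathbb C-0$ with

$$h''+t^{-1}h'=t\sinh h\cosh h,$$

such that $h+\frac12\log t$ is smooth at 0 and $h$ decays exponentially with all its derivatives. This is the Painlevé function of [MSWW, Section 3], rescaled.

With a flat model on $\mathbb C-0$, put

$$A=A^\flat+th'\,d\theta\,\mathbf n,\qquad a=\mathrm{Re}(\Phi\,dz\wedge dw),\qquad \Phi=z^{1/2}(\cosh h\,\sigma-i\sinh h\,[\mathbf n,\sigma]). \tag{5.1}$$

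This pair is smooth on the extended bundle, and $\Phi$ is nowhere zero. It obeys $\nabla_{\bar z}\Phi=0$ and $F_{12}=\frac1{2i}[\Phi,\bar\Phi]$, which are equations (1.1) on $\mathbb C^2$ for a pair of this form.

Multiplying $\Phi$ by $r$ and replacing $h$ by $h(t/\rho)$ gives another solution. Let $L_2$ be its operator $L$, acting on sections that do not depend on $w$. The formula for $L^2$ implies, for any $\beta$ and compactly supported $u$, that

$$\|\varrho^\beta Du\|\lesssim\|\varrho^\beta L_2u\|+\|\varrho^{\beta-1}u\|. \tag{5.2}$$

Indeed, the zeroth order terms contribute at most a multiple of $\varrho^{-2}|u|^2+\varrho^{-1}|u||Du|$.

**Lemma 5.1**: *Suppose that $\frac12<\beta\le1$.*

- *For compactly supported $u$, $\|\varrho^{\beta-1}u\|+\|\varrho^\beta Du\|\lesssim\|\varrho^\beta L_2u\|$.*
- *$L_2$ has a linear right inverse $G$ with $\|\varrho^{-\beta}Ge\|+\|\varrho^{1-\beta}DGe\|\lesssim\|\varrho^{1-\beta}e\|$.*
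- *If $u$ is supported in the unit disc, then $\|u\|_4^2\lesssim\rho^{-2\varepsilon}\|u\|\,\|L_2u\|$.*

*Proof*: The first bullet is scale invariant, so take $r=1$. Outside a large disc, $L_2$ preserves the splitting into $u_\parallel$ and $u_\perp$ up to exponentially small terms. On $u_\parallel$ it is a sum of Cauchy-Riemann operators on $\mathcal I$-valued functions. Fourier analysis in $(\log t,\theta)$ gives the estimate there because $\beta\notin\mathbb Z+\frac12$. On $u_\perp$ it follows from (5.2) and $|Du_\perp|\gtrsim t^{1/2}|u_\perp|$.

By Rellich's lemma, it remains to show that $L_2u=0$ and $\varrho^{\beta-1}u\in L^2$ imply $u=0$. The same analysis at infinity shows that such a $u$ has $u_\parallel=O(t^{-3/2})$, while $u_\perp$ and its derivatives decay faster than any power.

The operator $L_2$ exchanges the components $(\xi,v_3,v_4,v_7)$ with the other four, so the two blocks can be treated separately. One has $L_2^2=D^*D$ on the $\xi$ component. The same holds on the whole first block because $\gamma_3,\gamma_4,\gamma_7$ anticommute with $L_2$. Integration by parts shows that this block of $u$ is zero.

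The second block is a variation $(\alpha,\psi)$ of $(A_{\bar z},\Phi)$. It obeys $\nabla_{\bar z}\psi+[\alpha,\Phi]=0$, and it is annihilated by the formal adjoint of $\zeta\mapsto(\nabla_{\bar z}\zeta,[\Phi,\zeta])$.

The complex bilinear product $\Phi\cdot\psi$ is holomorphic and $O(t^{-1})$, so it vanishes. Since $\Phi$ is nowhere zero, $\psi=[\Phi,\zeta_1]$ with $\zeta_1$ smooth and rapidly decaying. Then $\alpha-\nabla_{\bar z}\zeta_1$ commutes with $\Phi$, so it equals $q\Phi$ with $q=O(t^{-2})$.

Solve $\partial_{\bar z}p=q$ with $p=O(t^{-1}\log t)$. Then $(\alpha,\psi)=(\nabla_{\bar z}\zeta,[\Phi,\zeta])$ for $\zeta=\zeta_1+p\Phi$. Integration by parts has boundary term $O(t^{-1}\log t)$, and so $(\alpha,\psi)=0$.

The second bullet follows from the first by duality and (5.2).

For the third, let $R=\|u\|/\|L_2u\|$, which is $\lesssim1$. If $R\le\rho$, then (5.2) gives $\|Du\|\lesssim\|L_2u\|$, and the planar inequality $\|u\|_4^2\lesssim\|u\|\|Du\|$ suffices. If $R>\rho$, the same argument handles $(1-\chi(t/R))u$. The remaining piece $u'=\chi(t/R)u$ obeys, by the weighted Sobolev inequality and the first bullet,

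$$\|u'\|_4\lesssim\|\varrho^{-1/2}u'\|+\|\varrho^{1/2}Du'\|\lesssim\rho^{-\varepsilon}\|\varrho^{1/2+\varepsilon}L_2u'\|\lesssim\rho^{-\varepsilon}R^{1/2}\|L_2u\|.$$

This proves the third bullet. ∎

### c) The approximate solution

Write $Bz^{1/2}\Omega=\nu^\flat+i\nu^\sharp$ for the leading term of $\nu$. Now let $h$ stand for $h((r|B|)^{2/3}t)$, and let $\chi_Z$ be a fixed cut-off function on the tube. Define

$$\begin{aligned}A_r&=A^\flat+\chi_Z\,t\partial_th\,d\theta\,\mathbf n+(1-\chi(t/\rho))\,b\sigma,\\ a_r&=r\big(\nu-\chi(t/\rho)(\nu-\nu^\flat)\big)\sigma+r\chi_Z\big((\cosh h-1)\nu^\flat\sigma+\sinh h\,\nu^\sharp[\mathbf n,\sigma]\big).\end{aligned}$$

These expressions are global because $d\theta$, $\mathbf n$ and $\nu^\sharp$ all change sign with the normal orientation. They are smooth across $Z$, and they extend as $(A,r\nu\sigma)$ outside the tube. From now on $E$, $H$, $D$ and $L$ refer to this pair.

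Over a chart of $Z$ with coordinate $w$, choose frames with $B>0$, and use $B^{2/3}z$ as the coordinate on the normal discs. Then

$$L=B^{2/3}L_2+D_Z+\mathcal R,\qquad |\mathcal Ru|\lesssim\varrho^{1-\varepsilon}|Du|+|u| . \tag{5.3}$$

Here $D_Z=\gamma_3e_3+\gamma_4e_4$, with $e_3,e_4$ orthonormal vector fields in the variable $w$. The term $\mathcal R$ contains the $O(t)$ corrections to the metric, bounded connection terms, and the remainder $\nu-\nu^\flat\in\mathcal A^{3/2-\varepsilon}$.

The error $E$ is supported in the tube, and

$$|E|+|\partial_wE|\lesssim\rho^{-1-\varepsilon}e^{-t/(c_0\rho)} . \tag{5.4}$$

To see this where $t\le2\rho$, note that the terms of size $\rho^{-2}$ cancel by (5.1). The others come from tangential derivatives and from the corrections just listed. Where $t\ge2\rho$, the pair is the exact solution $(A,r\nu\sigma)$ plus an exponentially decaying term, and the same cancellation applies to that term.

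**Lemma 5.2**: *There is a section $u_1$, supported in the tube, with $\|Lu_1+(0,E)\|+\|u_1\|_4\lesssim\rho^{1/2-2\varepsilon}=r^{-0.32}$.*

*Proof*: Use a partition of unity on $Z$. Apply $-B^{-2/3}G$, with $\beta=\frac12+\varepsilon$, to $(0,E)$ on each normal disc, and cut off at a fixed radius. By (5.4), on each disc

$$\|\varrho^{-1/2-\varepsilon}u_1\|+\|\varrho^{1/2-\varepsilon}Du_1\|\lesssim\rho^{1/2-2\varepsilon},$$

with $D$ here that of the fiducial solution. The same bound holds for $\partial_wu_1$, since $G$ does not depend on $w$. Now use (5.3) and the weighted Sobolev inequality. ∎

### d) Estimates in the graph norm

Put $\|u\|_*=\|Lu\|+\|u\|$.

**Proposition 5.3**: *The following hold uniformly for large $r$.*

- *Near $Z$, $\|\varrho^{-1/2+\varepsilon}u\|\lesssim\|u\|_*$ and $\|u\|_4\lesssim\rho^{-\varepsilon}\|u\|_*$.*
- *On compact subsets of $X-Z$, $\|\nabla u_\parallel\|\lesssim\|u\|_*$. On compact subsets of $X-Z-\Gamma$, $\|\nabla u_\perp\|+r\|u_\perp\|\lesssim\|u\|_*$.*
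- *Near $\Gamma$, $\big\|\,|u'_\parallel|\,|u_\perp|\,\big\|\lesssim r^{1/4}\|u'\|_*\|u\|_*$ and $\|u_\perp\|_4^2\lesssim r^{3/4}\|u\|_*^2$.*
- *For all but at most one value of the holonomy around a circle of $\Gamma$, the following is true. If $r\to\infty$, $\|u\|_*$ is bounded and $Lu\to0$ in $L^2$ near the circle, then $u_\perp\to0$ in $L^2$ there.*

*Proof*: Multiplication by a fixed smooth function is bounded for $\|\cdot\|_*$, so $u$ can be localized.

*Part 1*: Let $u$ be supported over a chart of $Z$. The inequality (5.2) holds for $L$ as well, so $\|\mathcal Ru\|\lesssim\|Lu\|+\|\varrho^{-\varepsilon}u\|$. Since $L_2$ and $D_Z$ anticommute, the cross term in $\|(B^{2/3}L_2+D_Z)u\|^2$ is $\lesssim\|L_2u\|\|u\|$. Hence

$$\|L_2u\|+\|\partial_wu\|\lesssim\|Lu\|+\|\varrho^{-\varepsilon}u\| .$$

Lemma 5.1 gives $\|\varrho^{-1/2+\varepsilon}u\|\lesssim\|L_2u\|$. By interpolation, the right hand side above can then be replaced by $\|u\|_*$.

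Let $\hat u(z,k)$ be the Fourier transform in $w$. The embedding $\dot H^{1/2}(\mathbb R^2)\subset L^4$, Minkowski's inequality and the third bullet of Lemma 5.1 give

$$\|u\|_4^2\lesssim\int|k|\,\|\hat u(\cdot,k)\|_4^2\,dk\lesssim\rho^{-2\varepsilon}\|\partial_wu\|\,\|L_2u\| .$$

This proves the first bullet.

*Part 2*: On compact subsets of $X-Z$, the operator $L$ preserves the splitting up to exponentially small terms. On $u_\parallel$ it is a fixed elliptic operator $L_\infty$. On $u_\perp$ the formula for $L^2$ gives

$$\|\nabla u_\perp\|+r\big\||\nu|u_\perp\big\|\lesssim\|u\|_*+r^{1/2}\|u_\perp\| . \tag{5.5}$$

The second bullet follows.

*Part 3*: Let $u=u_\perp$ be supported near a circle of $\Gamma$. Use normal coordinates $x\in\mathbb R^3$ and arc length $x_4$. Identify $[\sigma,\cdot\,]$ with $i$, so that $u$ takes values in $\mathbb C^8$. Use a radial gauge in which $A=iA_4\,dx_4$ on the circle.

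Apply (5.5) to $u$ and then to $x_ju$. This gives $\|\nabla u\|\lesssim r^{1/2}\|u\|_*$ and $\big\||x|\nabla u\big\|+r\big\||x|^2u\big\|\lesssim\|u\|_*$. Therefore

$$L=L_3+\gamma_4(\partial_4+iA_4)+\mathcal R',\qquad\|\mathcal R'u\|\lesssim\|u\|_*,\qquad L_3=\sum_{j=1}^3\big(\gamma_j\partial_j+ir(\mathsf Hx)_j\gamma_{4+j}\big).$$

Here $\mathsf H(x_4)$ is the invertible normal derivative of $\nu$.

In singular value coordinates for $\mathsf H$, the operator $L_3^2$ is a sum of three commuting harmonic oscillators. So its kernel is spanned by a single unit Gaussian $\mathbf e(x_4)$, on which $\gamma_4$ acts as $\pm i$. On the orthogonal complement,

$$r^{1/2}\|u^\circ\|+r\big\||x|u^\circ\big\|\lesssim\|L_3u^\circ\| .$$

Write $u=\lambda(x_4)\mathbf e+u^\circ$. The derivative $\partial_4\mathbf e$ is bounded in $L^2(\mathbb R^3)$. Projecting the equation therefore gives $\|\partial_4\lambda\|+\|(L_3+\gamma_4\partial_4)u^\circ\|\lesssim\|u\|_*$. The cross term in the square of the last norm is

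$$\lesssim r\big\||x|u^\circ\big\|\,\|u^\circ\|\lesssim r^{-1/2}\|L_3u^\circ\|^2 .$$

It follows that $\|\partial_4u\|+r^{1/2}\|u^\circ\|\lesssim\|u\|_*$.

For compactly supported functions on $\mathbb R^3\times S^1$, the embeddings $\dot H^1(\mathbb R^3)\subset L^6$ and $\dot H^{1/2}(\mathbb R^3)\subset L^3$ give

$$\|pq\|\lesssim\|\nabla p\|\,\|\nabla q\|^{1/2}(\|\partial_4q\|+\|q\|)^{1/2}.$$

Take $q=|u_\perp|$, and take $p=|u'_\parallel|$ or $|u_\perp|$. This proves the third bullet.

*Part 4*: In the situation of the last bullet, $u^\circ\to0$ and a subsequence of the functions $\lambda$ converges in $L^2$. Pair $Lu$ with a cut-off of $\mu(x_4)\mathbf e$, with $\mu$ smooth. The section $L(\mu\mathbf e)$ is bounded in $L^2$. Rescaling $x$ by $r^{1/2}$ shows that its $\mathbf e$ component tends to

$$\pm i(\mu'+iA_4\mu)+\vartheta\mu,$$

where the function $\vartheta$ depends only on $(g,\nu)$ near the circle. The limit of $\lambda$ solves the adjoint of this first order equation. A non-zero periodic solution exists for at most one value of $\exp(i\oint A_4)$. ∎

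### e) Uniform invertibility

Let $\mathcal K_1=\mathfrak h\sigma$, and let $\mathcal K_2$ be the span of the sections $\varsigma_j\sigma$ from Lemma 4.2. Let $\Pi$ be the $L^2$ projection to $\mathcal K=\mathcal K_1\oplus\mathcal K_2$.

**Proposition 5.4**: *For large $r$, the map $(u,\ell)\mapsto(Lu+\ell,\Pi u)$ from $L^2_1\oplus\mathcal K$ to $L^2\oplus\mathcal K$ is invertible, and*

$$\|u\|_*+\|\ell\|\lesssim\|Lu+\ell\|+\|\Pi u\| . \tag{5.6}$$

*In addition, every section $\xi$ of $\mathfrak G$ and every $\ell_1\in\mathcal K_1$ obey*

$$\|\xi\|+\|D\xi\|+\|\ell_1\|\lesssim\|D\xi+\ell_1\| . \tag{5.7}$$

*Proof*: There are three parts.

*Part 1*: If (5.7) fails, take a sequence with $r\to\infty$, with left side equal to 1 and with right side tending to 0. The functions $|\xi|$ are bounded in $L^2_1$, so they do not concentrate in $L^2$. Off $Z\cup\Gamma$, the part $\xi_\perp$ tends to zero.

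The limits obey $d\xi_\infty+\alpha=0$ with $\alpha\in\mathfrak h$. Thus $\alpha=0$. Then $\xi_\infty$ is a parallel section of the non-trivial bundle $\mathcal I$, so it is zero. This contradicts the normalization.

*Part 2*: The map in question is self-adjoint and Fredholm, so it suffices to prove (5.6). Suppose that $r\to\infty$, that the left side equals 1, and that the right side tends to 0. Write $u=(\xi,v)$ and $\ell=\ell_1+\ell_2$.

Pair $Lu+\ell$ with $D\xi+\ell_1$. Here $H\ell_1=0$, and $\ell_2$ is pointwise orthogonal to $D\xi+\ell_1$. Hence

$$\|D\xi+\ell_1\|^2\le o(1)\|D\xi+\ell_1\|+c_0\int|E||v||\xi| .$$

By (5.4), the integral is $\lesssim\rho^{1/4-2\varepsilon}\|\varrho^{-1/2+\varepsilon}v\|\,\|\varrho^{-3/4}\xi\|$. The last factor is $\lesssim\|\xi\|+\|D\xi\|$ by the Sobolev inequality on the normal discs. So Proposition 5.3 and (5.7) show that $\xi$ and $\ell_1$ tend to zero.

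*Part 3*: By Proposition 5.3, a subsequence of the sections $u$ converges strongly in $L^2(X)$. The limit is $u_\infty=(0,\alpha,\beta)\sigma$, with $\alpha$ a 1-form and $\beta$ self-dual. It obeys $L_\infty u_\infty+\ell_2=0$ on $X-Z$, where $\ell_2$ now denotes the limit. In particular $d^*\alpha=0$ and $d\beta=0$.

The following identity supplies the boundary condition at $Z$:

$$\langle u_\infty,L_\infty(\psi\sigma)\rangle+\langle\ell_2,\psi\sigma\rangle=0\quad\text{for self-dual }\psi=\mathrm{Re}(cz^{-1/2}\Omega)\ \text{modulo }\mathcal A^{1/4}. \tag{5.8}$$

It holds for $\psi\in\mathcal A^{1/4}$, because such forms are $L^2_1$ limits of forms with compact support in $X-Z$.

For the leading term, use the translation modes $r^{-1}(\iota_VF_A,\nabla_Va)$ of the fiducial solution, with $V$ a constant vector in $\mathbb C$. They lie in the kernel of $L_2$. They have norm $\lesssim\varrho^{-1/2}$, and $D$ of them has norm $\lesssim\varrho^{-3/2}$. Off the origin they converge exponentially fast to $\frac12\mathrm{Re}(Vz^{-1/2}\Omega)\sigma$.

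Multiply these modes by functions of $w$ and by a fixed radial cut-off. By (5.3), $L$ of the result has norm $\lesssim t^{-1/2-\varepsilon}$, which is square integrable. Pair with $Lu+\ell$ and use dominated convergence to obtain (5.8).

By Lemma 2.1, (5.8) applies to $\psi\in\mathcal H^+$. With Lemma 4.2, this shows that $\ell_2=0$, and hence that $(d\alpha)^+=0$.

It also applies to $\psi=(S\eta)^+$, with $\eta$ anti-self-dual, smooth and compactly supported in $X-Z$. Since $d\psi=-d\eta$, this shows that $(d\alpha)^-=0$.

Thus $\alpha$ is an $L^2$ harmonic 1-form and $\beta\in\mathcal H^+$. The condition $\Pi u_\infty=0$ makes both zero. So $u$, $\ell$ and $Lu$ all tend to zero in $L^2$, which is a contradiction. ∎

## 6. Proof of Theorem 4.1

The obstruction in $\mathcal H^+$ is removed by varying $y$. The obstruction in $H^1(X-Z;\mathcal I)$ is removed by finding a critical point of a function on a torus. The proof has three parts.

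*Part 1*: For $\alpha\in\mathfrak h$, put

$$\mathbf A_{y,\alpha}=(A_r+\alpha\sigma,\ a_r+r(\nu_y-\nu)\sigma).$$

Identify the bundles for $g_y$ with those for $g$ by isometries that are the identity near $Z\cup\Gamma$. Let $W_y$ be the functional for $g_y$, and define

$$\mathcal F(v,y,\alpha)=W_y(\mathbf A_{y,\alpha}+v)-W_y(\mathbf A_{y,\alpha})=\langle E_y,v\rangle+\tfrac12\langle H_yv,v\rangle+\tfrac13\langle\mathcal Q(v),v\rangle .$$

The subtracted term does not depend on $\alpha$.

The difference $E_y-E$ comes from the $g_y$-self-dual part of $f$ and does not depend on $r$. It equals $\ell_2(y)+O(|y|^2)$, where $\ell_2$ is a linear isomorphism onto $\mathcal K_2$. The second bullet of Proposition 5.3 shows that the $y$-derivatives of $H_y$ are uniformly bounded from the norm $\|\cdot\|_*$ to $L^2$.

Let $L$, $H$ and $D$ be those of $\mathbf A_{0,\alpha}$. For fixed $\alpha$, consider the following equations for $\xi$, $v$, $y$ and $\ell_1\in\mathcal K_1$:

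$$E_y+H_yv+\mathcal Q(v)+D\xi+\ell_1=0,\qquad D^*v=0,\qquad v\perp\mathcal K_1,\qquad\partial_y\mathcal F=0 . \tag{6.1}$$

Their linear part is the map of Proposition 5.4, with $\ell=\ell_1+\ell_2(y)$.

*Part 2*: Let $\chi_\Gamma$ be a cut-off function equal to 1 near $\Gamma$. Let $\mathsf m$ multiply $u_\perp$ by $r^{\chi_\Gamma}$ and fix $u_\parallel$. Conjugation by $\mathsf m$ changes $L$ by a term of size $(\log r)|u_\perp|$, supported where $r\|u_\perp\|\lesssim\|u\|_*$. So (5.6) remains true with $\|\mathsf mu\|_*$ and $\|\mathsf m(Lu+\ell)\|$ in place of the unweighted norms.

Brackets of two parallel parts vanish. Brackets of two perpendicular parts are parallel, and near $\Gamma$ they gain a factor $r^{-2}$ from the weight. Proposition 5.3 therefore gives

$$\|\mathsf m\mathcal Q(v)\|\lesssim r^{1/4}\|\mathsf mu\|_*^2,$$

with the corresponding bilinear bound. The other nonlinear terms in (6.1) involve $y$ or its derivative, and they have uniform quadratic bounds.

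Write $u=u_1+u'$, with $u_1$ from Lemma 5.2. The resulting equations for $(u',y,\ell_1)$ have an inhomogeneous term $\lesssim r^{-0.32}$. The linear term created by $u_1$ has norm $\lesssim\rho^{-\varepsilon}r^{-0.32}$. Since $0.3>\frac14$, the contraction mapping theorem gives, for large $r$, a unique solution with

$$\|\mathsf mu'\|_*+|y|+\|\ell_1\|\le r^{-0.3}.$$

It depends differentiably on $\alpha$, and $\|v\|_4\to0$ as $r\to\infty$.

*Part 3*: Suppose that $\alpha\in\mathfrak h$ has periods in $4\pi\mathbb Z$ on the double cover. Its primitive, based on the branch locus, defines a rotation about $\sigma$ that is the identity near $Z$. This gauge transformation adds $\alpha\sigma$ to the connection and preserves all other ingredients of (6.1).

By uniqueness, $\mathcal F(v(\alpha),y(\alpha),\alpha)$ is periodic under a lattice in $\mathfrak h$. Choose $\alpha$ to be a critical point.

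Let $\mathcal G$ be the gradient of $W_y$ at $\mathbf A_{y,\alpha}+v$. By (6.1), $\mathcal G=-(D\xi+\ell_1)$. Hence (5.7) gives

$$\|\xi\|_4+\|D\xi\|+\|\ell_1\|\lesssim\|\mathcal G\| .$$

Gauge invariance makes $\mathcal G$ orthogonal to the infinitesimal gauge action of $\xi$ at $\mathbf A_{y,\alpha}+v$. This action differs from $D\xi$ by $[v,\xi]$ and a term of norm $\lesssim|y|\,\|D\xi\|$. Therefore

$$|\langle\mathcal G,D\xi\rangle|\lesssim(\|v\|_4+|y|)\,\|\mathcal G\|^2 .$$

Now differentiate the periodic function in the direction $\ell_1$. There are three terms.

- The explicit dependence on $\alpha$ gives $\langle\mathcal G,\ell_1\rangle$, up to an error $\lesssim|y|\,\|\mathcal G\|^2$ from the identification of bundles.
- The dependence through $y$ gives zero, because $\partial_y\mathcal F=0$.
- The dependence through $v$ gives $\langle\mathcal G,\dot v\rangle$. Differentiating the two constraints in (6.1) shows that this equals $\langle[\ell_1,\xi],v\rangle$.

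Their sum is zero, so $|\langle\mathcal G,\ell_1\rangle|\lesssim(\|v\|_4+|y|)\|\mathcal G\|^2$. Adding the two bounds gives $\|\mathcal G\|^2\le o(1)\|\mathcal G\|^2$. Thus $\mathcal G=0$, and $\mathbf A_{y,\alpha}+v$ solves (1.1) for $g_y$.

The section $u$ is an $L^2_1$ solution of a first order elliptic system with a quadratic nonlinearity in dimension 4. The standard regularity argument for such systems shows that it is smooth. Finally, $y\to0$ and $v\to0$ in $L^2_1(C)$, which gives the asserted estimate. ∎

## 7. Proofs of Theorems 1.2 and 1.3

### a) Harmonic forms on $\mathbb C\times T$

For $s\in\mathbb C$, put $\zeta_1=z+s\bar w$ and $\zeta_2=w-s\bar z$. Then

$$d\zeta_1\wedge d\zeta_2=dz\wedge dw+2is\,\omega_3+s^2d\bar z\wedge d\bar w .$$

So $q(\zeta_1,\zeta_2)\,d\zeta_1\wedge d\zeta_2$ is closed and self-dual for any holomorphic $q$. This is the classical Whittaker-Penrose construction.

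The complex closed self-dual forms that are homogeneous polynomials of a given degree constitute an irreducible representation of SO(4). The forms above span an invariant subspace, so they span all of it. The dependence on $s$ is polynomial, so the values $s\ne0$ suffice.

**Lemma 7.1** (compare [PS]): *For each even $d$, there is a closed self-dual homogeneous polynomial form of degree $d$ with no zeros on $\mathbb R^4-0$.*

*Proof*: Take $s=1$, and average $\mathrm{Im}((\zeta_1\zeta_2)^{d/2}d\zeta_1\wedge d\zeta_2)$ over the rotations of $z$ and of $w$. The $\omega_3$ component of the result is $2|w|^d$ where $z=0$ and $\pm2|z|^d$ where $w=0$.

Off these two planes, the orbits of rotations and dilations are hypersurfaces. The elliptic equation for a closed self-dual form thus reduces to a non-singular linear first order ODE. A non-zero solution of this ODE has no zeros. ∎

**Lemma 7.2**: *Fix a closed self-dual homogeneous polynomial form $Y$ of degree $d$, distinct points $p_1,\dots,p_M$ of $\{0\}\times T$, and a disc in this torus about each point. There is an exact self-dual form on $\mathbb C\times T$ that equals $Y+O(|x|^{d+1})$ at each $p_j$, and whose $\omega_3$ component is positive on $\{0\}\times T$ outside the discs.*

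*Proof*: Fix $s\ne0$. A trigonometric polynomial $q(w,\bar w)$ on $T$ extends as the holomorphic function $q(\zeta_2,\zeta_1/s)$. The corresponding form descends to $\mathbb C\times T$. It is exact if $q$ has mean zero, since each non-constant Fourier mode is a multiple of a Lie derivative of itself.

Trigonometric polynomials of mean zero realize arbitrary finite jets at the $p_j$. Summing over finitely many $s$ and taking the real part gives the required Taylor expansions.

Now choose a real $q$ of mean zero that vanishes to order $d+1$ at each $p_j$ and is positive outside the discs. Add a large multiple of $\mathrm{Im}(q\,d\zeta_1\wedge d\zeta_2)$ with $s=1$. On $\{0\}\times T$ this form equals $2q\,\omega_3$. ∎

The reflection $w\mapsto\bar w$ gives the anti-self-dual versions of both lemmas.

### b) The limiting configuration

Take $Q_*$, $K$ and $\epsilon_0$ from Proposition 3.2, increasing $K$ to be even. Choose an even $d>\deg Q_*$, and let $N$ be any even integer greater than $d$ and $K$. Let $Y$ and $Y'$ be the self-dual and anti-self-dual forms from Lemma 7.1 of degrees $d$ and $K$, scaled to have norm at most 1 on $\mathbb B_3$.

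Fix positive integers $n$ and $M$, a $C^\infty$ neighborhood of $g$, and a small flat disc $\Delta\subset\Sigma$ about $o$. Note that $N$ does not depend on these choices. The construction has three steps.

*Step 1*: Choose points $p_1,\dots,p_M\in Z_0$ and small disjoint balls $\mathbf B_j$ about them. Take the forms from Lemma 7.2 for $Y$ and $Y'$, using discs well inside these balls. Cut off their primitives in an annulus of $\Delta$, away from the balls. Add $\lambda$ times the resulting exact forms to $\nu_0$ and $f_0$.

The wedge product of the two sums has integral $\int\nu_0\wedge f_0=0$. So for small $\lambda>0$, Lemma 1.4 applies on the product of the annulus with $T$. It gives a metric as near to $g$ as desired, a closed self-dual form $\nu_1$, and a closed anti-self-dual form $f_1$ cohomologous to $f_0$.

Since $\nu_0$ has no $\omega_3$ component and vanishes only on $Z_0$, all zeros of $\nu_1$ lie in the balls $\mathbf B_j$. Since $N$ exceeds $d$ and $K$, in coordinates centered at $p_j$,

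$$\nu_1=\lambda Y+O(|x|^{d+1}),\qquad f_1=\lambda Y'+O(|x|^{K+1}).$$

Fix $\lambda$. Then fix a small $R$ such that neither form vanishes on the shells $R\le|x|\le2R$.

*Step 2*: For small $s>0$, the forms

$$Q=Q_*+\tfrac{\epsilon_0}{2\lambda}s^{-d}\nu_1(sx),\qquad Q'=\tfrac1{2\lambda}s^{-K}f_1(sx)$$

satisfy the hypotheses of Proposition 3.2. (Only the coefficient functions are rescaled here.) The branched forms supplied by that proposition extend, by means of their tails, to the ball of radius $2R/s$.

Undo the scalings. This gives branched forms on $|x|\le2R$. They differ from $\nu_1$ and $f_1$ on the shell by $O(s)$ in every $C^l$ norm, because $\deg Q_*<d$, $\deg Q''<K$, and the tails are bounded harmonic forms. Interpolate on the shell, using small primitives of the differences.

By Stokes's theorem, the wedge product of the interpolated forms has the same integral over $|x|\le2R$ as $\nu_1\wedge f_1$. This integral is zero, so Lemma 1.4 applies on each shell.

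For small $s$, the outcome is a metric in the given neighborhood, a surface $Z$ made of $M$ copies of the one in Proposition 3.1, a nondegenerate form $\nu$, and a closed anti-self-dual $L^2$ form $f_2$. Outside $\Delta\times T$ these forms equal $\nu_0$ and $f_0$.

*Step 3*: The class $[f_0]$ is integral, and $[f_0]^2=-2(N+1)$. Take an oriented plane bundle with Euler class $2n[f_0]$ and curvature $4\pi nf_1$, and add a trivial line spanned by $\sigma$. On each ball $|x|\le2R$, write $f_2=db$ and replace this connection by $A^\flat+4\pi n\,b\sigma$. The two are gauge equivalent near the boundary sphere. This defines a limiting configuration with $f=4\pi nf_2$.

The set $\Gamma$ lies in the balls $\mathbf B_j$, and $H^1(\mathbf B_j-Z;\mathcal I)=0$ by Proposition 3.1. This is the first hypothesis of Theorem 4.1. For the second, take $\tau$ to be a Thom form of a torus in $(\Sigma-\Delta)\times T$ on which $f_0$ has non-zero integral.

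The bundle has been changed only in balls, so it has $w_2=0$. To compute $p_1$, use a connection that is $A^\flat$ on the balls outside the tubes, and that is given in the tubes by the formula in Section 3a. Each copy of the surface contributes $e/4=4$. Hence $p_1=4n^2[f_0]^2+4M$, and the instanton number is

$$k=2n^2(N+1)-M . \tag{7.1}$$

### c) Conclusion

Fix an integer $k$. For each $n$ with $2n^2(N+1)>k$, choose $M$ so that (7.1) holds. Theorem 4.1 then gives a solution with instanton number $k$ for a metric in any prescribed neighborhood of $g$. This proves Theorem 1.3.

An SO(3) bundle over $\Sigma\times T$ with $w_2=0$ is determined by its instanton number. So with $k=k(P)$, all of these solutions are defined on $P$. For the $n$'th solution, take the metric within $2^{-n}$ of $g$ in $C^n$ and take $\Delta$ of radius less than $1/n$. Apply Theorem 4.1 with $C=X_n$, $\delta=1/n$ and $r_n\ge n$.

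On $X_n$ the limiting configuration has $\nu=\nu_0$ and $f=4\pi nf_0$. This gives the second assertion of Theorem 1.2. The first follows because $f_0$ vanishes only on $Z_0$. ∎
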